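\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,centering]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp non-uniqueness for 2D Euler with transport noise]{Sharp non-uniqueness for the 2D Euler equation with transport noise and unbounded vorticity}
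\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that spatially smooth transport noise never restores uniqueness for the unforced 2D Euler equation with vorticity in $L^p$, $p<\infty$. A single nonnegative datum has two Lagrangian solutions for all smooth divergence-free noise fields and all geometric rough paths. For Brownian noise of spatial regularity $\alpha\in(0,1]$, uniqueness in law fails whenever $p<1/(1-\alpha)$. For Kraichnan noise this is exactly the complement of the range in which uniqueness is known, so the threshold is sharp for every $\alpha$.
\end{abstract}
\maketitle

\section{Introduction}

A main reason for adding transport noise to the equations of fluid dynamics is the hope that it restores well-posedness \cite{Fla11}. Smooth noise does so for the linear transport equation \cite{FGP10} and for finitely many point vortices \cite{FGP11}. For ordinary differential equations, the effect becomes stronger as the driving path becomes rougher in time \cite{CG16}. The basic nonlinear test case is the 2D Euler equation
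\begin{equation}\label{eq:euler}
\partial_t w+u\cdot\nabla w+\sum_j\sigma_j\cdot\nabla w\,\dot Z^j=0,\qquad u=K_{BS}*w,\qquad w|_{t=0}=w_0,
\end{equation}
where the fields $\sigma_j$ are divergence-free and $K_{BS}$ is the Biot--Savart kernel.

For regular fields $\sigma_j$, Yudovich's uniqueness theorem for bounded vorticity \cite{Yud63} was extended to Brownian drivers in \cite{BFM16}, and to rough paths by Roveri and Triggiano \cite{RT24} and by Galeati, Leahy and Nilssen \cite{GLN25}. The last paper also constructs solutions for $w_0\in L^1\cap L^p$. Uniqueness for $L^p$ data has been obtained with noise that is rough in space. For Kraichnan noise of regularity $\alpha\in(0,1)$, following Coghi and Maurelli \cite{CM23} and Jiao and Luo \cite{JL}, Bagnara and Galeati \cite{BG26} proved it for $p\ge1/(1-\alpha)$, and observed that this exponent is scaling critical. These works leave open the range $p<1/(1-\alpha)$, and in particular every finite $p$ when the noise is smooth.

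Without noise, uniqueness in $L^p$ fails. This was shown by Vishik \cite{Vis18} for the forced equation, and very recently for the unforced one by Choi \cite{Cho26}, Coiculescu \cite{Coi26} and Hou, Qin, Song and Zhang \cite{HQSZa,HQSZb}. The unforced examples are cascades of unstable structures, in which the strain of each structure triggers the next larger one. One solution stays near the unstable equilibria at all scales and the other does not. Noise excites the instabilities at every scale and so destroys the first solution. These examples are therefore just the kind that noise might be expected to remove.

In this work, we prove that it cannot: uniqueness fails for \eqref{eq:euler} in the whole range left open above.

The geometry of our datum, a row of vortex clusters accumulating at a point and coupled through their strain, is that of \cite{Cho26,HQSZa}. The new ingredient is a cascade with two \emph{stable} states. Each cluster consists of three equal vortices and makes two excursions away from the collinear configuration. During the first one, it is sensitive to the strain emitted by the next smaller cluster in its second excursion. This strain determines the time of its own second excursion, and hence the phase of the strain that it emits in turn. From one scale to the next, the signal evolves approximately by a map of an interval with two superattracting fixed points. The smaller clusters that have already acted are not controlled, except through their moment of inertia, and this suffices for every $p>1$. All estimates use only the weak formulation and the sign of the vorticity, so they survive any perturbation that vanishes under rescaling.

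We also use classical tools: the symmetrized nonlinearity of Delort and Schochet \cite{Del91,Sch95}, confinement and second moment arguments in the spirit of \cite{MP93,ISG99,CJ98}, the integrability of three vortices \cite{Are79}, and Melnikov's method, applied to point vortices in \cite{Zig80}.

After the statements, Section \ref{sec:prel} describes the three-vortex orbit. Section \ref{sec:arrays} contains the a priori estimates for arrays of clusters, Section \ref{sec:relay} proves that the two states pass from one scale to the next, and Section \ref{sec:nonuniq} adds the noise.

\subsection{Main results}

We work on $\T^2=\R^2/2\pi\mathbb Z^2$ or on $\R^2$, for times $t\in[0,1]$. After multiplying $w$ by a constant, $K_{BS}$ equals $K(x)=x^\perp/|x|^2$ on the plane, and differs from $K$ by a smooth function near the origin on the torus. The nonlinear term is
\[
\cB(w,\varphi)=\frac12\iint K_{BS}(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))\,w(x)w(y)\,dx\,dy .
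\]
It equals $\la uw,\nabla\varphi\ra$ if $w\in L^1\cap L^p$ with $p\ge4/3$.

Let $\sigma_1,\dots,\sigma_d\in C^\infty(\T^2,\R^2)$ be divergence-free. Let $\mathbf Z$ be a geometric $\mathfrak p$-rough path, with any $\mathfrak p\ge1$, and let $\Phi$ be the flow of $d\Phi=\sum_j\sigma_j(\Phi)\,d\mathbf Z^j$.

\begin{definition}\label{def:rough}
A function $w\in C_tL^p$ is a \emph{Lagrangian solution} of \eqref{eq:euler} if
\begin{equation}\label{eq:mild}
\la w_t,\varphi\circ\Phi_t^{-1}\ra=\la w_0,\varphi\ra+\int_0^t\cB(w_r,\varphi\circ\Phi_r^{-1})\,dr\qquad\forall\varphi\in C^2,
\end{equation}
and $w_t=(\Phi_t\circ X_t)_\#w_0$, where $X$ is the DiPerna--Lions flow of $(\nabla\Phi_t)^{-1}u_t\circ\Phi_t$.
\end{definition}

\begin{remark}
Let $\mathfrak p\in[2,3)$ and let $\omega_Z$ be a control for $\mathbf Z$. Apply \eqref{eq:mild} to $\varphi\circ\Phi_t$, with $\varphi$ smooth, and expand $\Phi_t\circ\Phi_s^{-1}$ to second order. This gives the expansion of $\la w_t-w_s,\varphi\ra$ that defines solutions in \cite{RT24}, with a remainder of order $\omega_Z(s,t)^{3/\mathfrak p}+|t-s|\,\omega_Z(s,t)^{1/\mathfrak p}$.
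\end{remark}

A \emph{Brownian noise of exponent} $\alpha\in(0,1]$ is a field $\sum_j\sigma_jW^j$, with independent Brownian motions $W^j$ and divergence-free $\sigma_j$, of one of the following two types:
\begin{itemize}
\item there are finitely many $\sigma_j$, all in $C_b^\infty$;
\item $\sum_j\sigma_j(x)\otimes\sigma_j(y)=\mathsf C(x-y)$, where $|\mathsf C(0)-\mathsf C(x)|\lesssim|x|^{2\alpha}$.
\end{itemize}
The Kraichnan noise of exponent $\alpha\in(0,1)$ on $\R^2$ is of the second type. It has $\mathsf C(x)=c\int\la l\ra^{-2-2\alpha}P_l^\perp e^{il\cdot x}dl$, where $P^\perp_l$ projects onto $l^\perp$. Put $\mathsf A(x)=\sum_j\sigma_j(x)\otimes\sigma_j(x)$.

\begin{definition}
A \emph{weak solution} of \eqref{eq:euler} with Brownian noise is an adapted, weakly continuous process $w\in L^\infty_{\omega,t}(L^1\cap L^p)$ such that, for all $\varphi\in C_c^\infty$,
\[
d\la w,\varphi\ra=\Big[\cB(w,\varphi)+\tfrac12\la w,\operatorname{div}(\mathsf A\nabla\varphi)\ra\Big]dt+\sum_j\la w,\sigma_j\cdot\nabla\varphi\ra\,dW^j .
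\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $p\in(1,\infty)$ and $\alpha\in(1-1/p,1]$. There is a nonnegative, compactly supported $w_\star\in L^p$, smooth away from the origin and of arbitrarily small norm, such that the following statements hold for $w_0=w_\star+\bar w_0$ and every $\bar w_0\in L^1\cap L^\infty$.
\begin{enumerate}
\item (Section \ref{sec:rough}) On $\T^2$, for all smooth divergence-free $\sigma_1,\dots,\sigma_d$ and every geometric rough path $\mathbf Z$, equation \eqref{eq:euler} has two Lagrangian solutions in $C_tL^p$. They do not coincide on any interval $[0,\tau]$, $\tau>0$.
\item (Section \ref{sec:brown}) On $\T^2$ or $\R^2$, for every Brownian noise of exponent $\alpha$, there is a stochastic basis carrying two weak solutions of \eqref{eq:euler} driven by the same Brownian motions. Their laws on $[0,\tau]$ are mutually singular for every $\tau>0$.
\end{enumerate}
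\end{theorem}

In particular, the data with more than one solution are dense in $L^p$. If $\bar w_0\ge0$, the solutions are nonnegative. Combining the construction with \cite[Theorem 1.1]{BG26} gives a complete answer for Kraichnan noise.

\begin{corollary}\label{cor:sharp}
Consider \eqref{eq:euler} on $\R^2$ with Kraichnan noise of exponent $\alpha\in(0,1)$, and let $p\in(1,\infty)$. Pathwise uniqueness holds for all $w_0\in L^p\cap\dot H^{-1}$, in the class
\begin{equation}\label{eq:class}
L^\infty_{\omega,t}L^p\cap L^2_{\omega,t}(\dot H^{-1}\cap\dot H^{-\alpha})
\end{equation}
of \cite{BG26}, if and only if $p\ge1/(1-\alpha)$. For smaller $p$, uniqueness in law fails too.
\end{corollary}

The ``if'' part is the theorem of Bagnara and Galeati.

\begin{remark}
Statement (1) is pathwise. It applies to every realization of the rough path lift of a fractional Brownian motion, but it makes no claim of adaptedness. The solutions in (2) are adapted, and weak in the probabilistic sense.
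\end{remark}

\section{Preliminaries}\label{sec:prel}

\subsection{Notation and parameters}

We identify $\R^2$ with $\C$, so that $K(x)=i/\bar x$, and write $\la x\ra=(1+|x|^2)^{1/2}$. Fix a smooth radial function $\chi$ with $\mathbf 1_{B_1}\le\chi\le\mathbf 1_{B_2}$. Set $\chi_R=\chi(\cdot/R)$, $\bar\chi_R=\chi_R/\int\chi_R$ and $K_R=(1-\chi_R)K$. Let
\[
H_\phi(x,y)=\tfrac12K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y)),\qquad H_\phi(x,x)=0 .
\]
Then $|H_\phi|\le\|\nabla^2\phi\|_\infty$. Moreover, $H_\phi(x,y)=0$ if, on a ball containing $x$ and $y$, $\phi$ is a multiple of $|\cdot|^2$ plus an affine function.

Throughout, $\beta\in(0,2)$ is given. We first choose $\rho\in(0,1/4]$ small and then $D$ large, and we put
\[
m=\rho^{2-\beta},\qquad\Lambda=\rho^{-\beta}=m/\rho^2\ge101,\qquad c_j=D\rho^j .
\]
The cluster of level $j$ will have size $\rho^j$, mass $3m^j$, center $c_j$ and time scale $\Lambda^{-j}$.

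In Sections \ref{sec:prel}--\ref{sec:relay}, constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $\beta$ and $\rho$, but not on $D$ or on the solution. Constants in $O_*(\cdot)$ are also independent of $\rho$. The symbol $o(1)$ refers to $D\to\infty$, uniformly in time and in the solution. Finally, $O(D^{-\infty})$ means $O(D^{-n})$ for every $n$.

\subsection{Three equal vortices}

Let $\varpi=e^{2\pi i/3}$. Three points with barycenter $0$ can be written uniquely as
\[
\zeta_a(z)=\varpi^az_1+\varpi^{-a}z_2,\qquad a=0,1,2,
\]
and we call $z=(z_1,z_2)\in\C^2\simeq\R^4$ their \emph{shape}. Put $\mathsf d=z_1^3-z_2^3$, which vanishes exactly at collisions. We have
\[
\sum_{b\ne a}\frac1{\zeta_a-\zeta_b}=\frac{\varpi^{-a}z_1^2-\varpi^{a}z_2^2}{\mathsf d}.
\]
Hence the points $\zeta_a(e^{it}z(t))$ move as three unit vortices if and only if
\begin{equation}\label{eq:F}
\dot z=F(z):=i\big(\bar z_1^2/\bar{\mathsf d}-z_1,\ -\bar z_2^2/\bar{\mathsf d}-z_2\big).
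\end{equation}
This system conserves $|z|$ and $|\mathsf d|$, and therefore $h(z)=|\mathsf d|^2/|z|^6-\frac12$. The quadrupole moment of the shape is $Q(z)=\sum_a\zeta_a^2=6z_1z_2$. An external strain $\zeta\mapsto-i\overline{S\zeta}$, with $S\in\C$, adds to \eqref{eq:F} the term $\Sigma_{Se^{2it}}(z)$, where
\[
\Sigma_S(z)=-i\bar S(\bar z_2,\bar z_1).
\]
The collinear shape $E_-=(1,-1)/\sqrt2$ is an equilibrium. Set
\[
\lambda=\sqrt3,\qquad q(t)=\frac{1-ie^{2\lambda t}}{1+e^{-i\pi/6}e^{2\lambda t}},\qquad q_\infty=q(+\infty)=e^{-i\pi/3}.
\]

\begin{lemma}\label{lem:three}
There are a solution $z^*$ of \eqref{eq:F} and an equilibrium $E_+$ with the following properties.
\begin{enumerate}
\item $|z^*(t)-E_\pm|\lesssim e^{-\lambda|t|}$ for $\pm t\ge0$, and $Q(z^*(t))=-3q(t)$. The matrices $F'(E_\pm)$ have eigenvalues $\lambda,-\lambda,0,0$. The propagator of $\dot\xi=F'(z^*)\xi$ from $s$ to $t$ has norm $\lesssim e^{\lambda|t-s|}$.
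\item The function $\psi^*=\nabla h(z^*)$ solves $\dot\psi^*=-F'(z^*)^T\psi^*$, and $|\psi^*(t)|\asymp e^{-\lambda|t|}$. As $t\to+\infty$, $\psi^*(t)=e^{-\lambda t}e_+^*+O(e^{-2\lambda t})$, where $F'(E_+)^Te_+^*=\lambda e_+^*$. Moreover,
\begin{equation}\label{eq:sens}
\psi^*(t)\cdot\Sigma_S(z^*(t))=-\tfrac32\re(S\dot q(t)).
\end{equation}
\item There is a solution $z^{**}$, the image of $z^*$ under a linear symmetry of \eqref{eq:F}, such that $Q(z^{**})=-3q_\infty q$ and $z^{**}(t)=E_++e^{\lambda t}e_++O(e^{2\lambda t})$ as $t\to-\infty$. Here $F'(E_+)e_+=\lambda e_+$ and $\kappa:=e_+^*\cdot e_+>0$.
\item $J:=\int_\R e^{2it}\dot q(t)\,dt\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The system is invariant under the rotations $z\mapsto e^{i\theta}z$ and under the maps $z\mapsto(\varpi z_1,\varpi^{-1}z_2)$ and $z\mapsto(-z_2,-z_1)$. The last two maps preserve $Q$.

Write $z=(1+v_1,-1-v_2)/\sqrt2$ and $v_\pm=v_1\pm v_2$. The linearization at $E_-$ is
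\[
\dot v_+=-i(v_++\bar v_+),\qquad\dot v_-=i(2\bar v_--v_-).
\]
The first block is nilpotent. The second has eigenvalues $\pm\lambda$, with $\re v_-\ne0$ on its eigenvectors. The symmetry $(-z_2,-z_1)$ fixes $E_-$ and exchanges the two branches of its unstable manifold.

Let $z^*$ be one of these branches. On it, $|z|=1$ and $|\mathsf d|^2=1/2$. For $n=|z_1|^2-|z_2|^2$ and $c=\bar z_1^3z_2^3$ we then have $8\re c=3n^2-1$ and $64|c|^2=(1-n^2)^3$. Equation \eqref{eq:F} gives
\[
\dot n=8\im c,\qquad\frac d{dt}\arg z_k=2|z_k|^4-\frac{2\re c}{|z_k|^2}-1 .
\]
Thus $\dot n^2=n^2(3-6n^2-n^4)$. Since $n$ is analytic and not constant, after a time shift
\[
n^2=\Big(1+\frac2{\sqrt3}\cosh2\lambda t\Big)^{-1}.
\]
The derivatives of $\arg z_k$ are smooth functions of $n$ vanishing at $n=0$. So $z^*$ converges at rate $\lambda$ to a point $E_+$ with $|z_1|=|z_2|$ and $z_1^3=-z_2^3$. Such a point is the image of $E_-$ under a rotation and a power of the second symmetry. Furthermore,
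\[
|Q|=3\sqrt{1-n^2},\qquad\frac d{dt}\arg Q=2+n^2-\frac2{1-n^2}=n^2-\frac{\sqrt3}{\cosh2\lambda t}.
\]
The function $-3q$ satisfies the same two identities and has the same limit at $-\infty$. The bound on the propagator holds because $F'(z^*)-F'(E_\pm)$ is integrable at $\pm\infty$. This proves (1).

Differentiating $\nabla h\cdot F=0$ gives the adjoint equation. On the level set $|z|=1$, $h=0$, one computes
\[
\nabla|\mathsf d|^2\cdot\Sigma_S=3\re\big(S(z_1F_2+z_2F_1+2iz_1z_2)\big),\qquad\nabla|z|^2\cdot\Sigma_S=4\re(iSz_1z_2).
\]
Hence $\nabla h\cdot\Sigma_S=3\re(S(z_1F_2+z_2F_1))$, which is \eqref{eq:sens}. In particular $\psi^*(0)\neq0$, and the propagator bound gives $|\psi^*(t)|\gtrsim e^{-\lambda|t|}$. The upper bound and the expansion follow from $\nabla h(E_\pm)=0$ and the stable manifold theorem. The adjoint equation shows that $e_+^*\ne0$ is a left eigenvector. This proves (2).

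Both unstable branches at $E_+$ are images of $z^*$ and have quadrupole $-3q_\infty q$. As $\lambda$ is a simple eigenvalue, $\kappa>0$ for one of them, which proves (3).

Finally, with $k=e^{-i\pi/6}$ and $x=e^{2\lambda t}$,
\[
J=-(i+k)\int_0^\infty\frac{x^{i/\sqrt3}}{(1+kx)^2}\,dx=-(i+k)k^{-1-i/\sqrt3}\frac{\pi/\sqrt3}{\sinh(\pi/\sqrt3)}\neq0.\qedhere
\]
\end{proof}

We fix a compact, rotation invariant neighbourhood $\mathcal K$ of the orbits $z^*$ and $z^{**}$ that contains no collisions.

We will often use the following consequence of (1). Let $\hat z$ be a rotated and time-shifted copy of $z^*$ or $z^{**}$. Suppose that, on an interval of length $O(\log D)$,
\[
|\dot\xi-F'(\hat z)\xi|\lesssim(D^{-1}+|\xi|)|\xi|+g_0
\]
whenever $|\xi|$ is small, where $g_0$ is a constant. Then
\begin{equation}\label{eq:gron}
|\xi(t)|\lesssim e^{\lambda|t-s|}(|\xi(s)|+g_0),
\end{equation}
as long as the right-hand side stays below a small constant. Indeed, Duhamel's formula and Gr\"onwall's lemma give \eqref{eq:gron} while $\int(D^{-1}+|\xi|)\le1$, and \eqref{eq:gron} improves this condition.

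\section{Vortex arrays in a moving frame}\label{sec:arrays}

There is no noise in this section or in the next. We study the objects that will arise by zooming in on the origin.

\begin{definition}
A \emph{cluster of level} $j\in\mathbb Z$ is a nonnegative measure of mass $3m^j$, with barycenter $c_j$ and support in $\overline B(c_j,3\rho^j)$. An \emph{array} is the sum of one cluster of each level. For a shape $z$ with $|z|\le2$, and with $\epsilon=e^{-D}$, we define the cluster
\[
\Gamma_j[z]=m^j\sum_{a=0}^2\bar\chi_{\epsilon\rho^j}\big(\cdot-c_j-\rho^j\zeta_a(z)\big).
\]
\end{definition}

An array has infinite mass, so we subtract the velocity $(K_D*\mu)(0)$ induced at the origin by distant sources. Define
\begin{gather*}
\widetilde H_\phi(x,y)=H_\phi(x,y)-\tfrac12\nabla\phi(x)\cdot K_D(-y)-\tfrac12\nabla\phi(y)\cdot K_D(-x),\\
\cN(\mu,\phi)=\iint\widetilde H_\phi\,d\mu\,d\mu .
\end{gather*}
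For $\phi\in C_c^2$ the kernel $\widetilde H_\phi$ is bounded, it vanishes unless one variable lies in the support of $\phi$, and it decays like the inverse square of the other variable.

\begin{definition}
A \emph{frame solution} is a vaguely continuous path $(\mu_t)_{t\le T}$ of nonnegative measures on $\C$ such that, for some $M<\infty$,
\begin{equation}\label{eq:morrey}
\mu_t(B(x,R))\le MR^{2-\beta}\qquad\text{for all }t,x,R,
\end{equation}
and $\la\mu_t,\phi\ra=\la\mu_0,\phi\ra+\int_0^t\cN(\mu_s,\phi)\,ds$ for all $\phi\in C_c^2$.
\end{definition}

In the rest of the section, $\mu$ is a frame solution, $\mu_0$ is an array and $T\lesssim\log D$. No constant depends on $M$. We put $\ell=\exp\sqrt{\log D}$, so that $\ell=D^{o(1)}$ and $T\ell^{-c}\to0$ for all $c>0$. We also set
\[
\cJ=\{j:\ell^{-1}\le\rho^j\le\ell\},\qquad V=\{x:|x|\le D\ell^2,\ \operatorname{dist}(x,\operatorname{supp}\mu_0)\ge D^{1/4}\}.
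\]

\subsection{A priori estimates}

\begin{lemma}\label{lem:conf}
We have $\mu_t(B_R)\lesssim(R/D)^{2-\beta}$ for $R\ge D$, and $\mu_t(V)=O(D^{-\infty})$. If $\phi\in C^2_c$, $\|\phi\|_{C^2}\le D^{O(1)}$ and $\nabla\phi$ is supported in $V$, then $\la\mu_t-\mu_0,\phi\ra=O(D^{-\infty})$.
\end{lemma}

\begin{proof}
Let $N(t)=\sup_{R\ge D}(R/D)^{\beta-2}\mu_t(B_R)$, which is bounded by \eqref{eq:morrey}. If $\nabla\phi$ is supported in a set $G\subset B_R$ with $R\ge D$, we claim that
\begin{equation}\label{eq:basic}
|\cN(\mu_t,\phi)|\lesssim N(t)\,(R/D)^2\,\|\nabla^2\phi\|_\infty\,\mu_t(G).
\end{equation}
Indeed, only pairs with a point in $G$ contribute, and $\|\nabla\phi\|_\infty\lesssim R\|\nabla^2\phi\|_\infty$. If the other point $y$ lies in $B_{2R}$, we use
\[
\mu_t(B_{2R})\lesssim N(R/D)^2,\qquad\int_{B_{2R}}|K_D|\,d\mu_t\lesssim NR/D^2 .
\]
Otherwise we use $|K(x-y)-K(-y)|\lesssim R|y|^{-2}$ and $\int_{|y|>2R}|y|^{-2}d\mu_t\lesssim N/D^2$.

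Taking $\phi=\chi_R$ gives $N(t)\lesssim1+D^{-2}\int_0^tN^2$. Since $T\lesssim\log D$, it follows that $N\lesssim1$.

Next, fix $n_0$. For $0\le n\le n_0$, let $G_n$ be the set where
\[
|x|\le(2-n/n_0)D\ell^2,\qquad\operatorname{dist}(x,\operatorname{supp}\mu_0)\ge\tfrac12(1+n/n_0)D^{1/4}.
\]
Choose $\phi_n$ with $\mathbf 1_{G_{n+1}}\le\phi_n\le\mathbf 1_{G_n}$ and $\|\nabla^2\phi_n\|_\infty\lesssim_{n_0}D^{-1/2}$. By \eqref{eq:basic},
\[
\sup_t\mu_t(G_{n+1})\le D^{-1/2+o(1)}\sup_t\mu_t(G_n).
\]
As $G_{n_0}=V$ and $n_0$ is arbitrary, the second claim follows. The third is \eqref{eq:basic} again.
\end{proof}

For $j\in\cJ$, the annulus $D^{1/3}\le|x-c_j|\le D\rho^j/3$ is contained in $V$. Let $\mu^j_t$ be the restriction of $\mu_t$ to $B^j=B(c_j,D^{1/2})$. Define its quadrupole and the exterior field acting on it by
\begin{gather*}
Q_j(t)=\la\mu_t^j,(x-c_j)^2\ra,\\
f_j(t,x)=\int\big[K(x-y)\mathbf 1_{|y-c_j|>D\rho^j/3}-K_D(-y)\big]\mu_t(dy).
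\end{gather*}
By Lemma \ref{lem:conf}, $|\nabla^nf_j|\le D^{-1-n+o(1)}$ on $B^j$ for each $n\ge0$. We test the equation with $\phi\,\chi_{D^{1/2}}(\cdot-c_j)$ and discard the mass in $V$. This gives
\begin{equation}\label{eq:local}
\la\mu_t^j-\mu_0^j,\phi\ra=\int_0^t\Big[\iint H_\phi\,d\mu_s^j\,d\mu_s^j+\la\mu_s^j,f_j\cdot\nabla\phi\ra\Big]ds+O(D^{-\infty})
\end{equation}
whenever the $C^2$ norm of $\phi$ near $c_j$ is $D^{O(1)}$. Test functions that are Lipschitz in time are allowed too, with the usual extra term. The choices $\phi=1$, $x-c_j$ and $|x-c_j|^2$ have $H_\phi=0$. They yield
\begin{equation}\label{eq:moments}
\begin{gathered}
\la\mu_t^j,1\ra=3m^j+O(D^{-\infty}),\qquad|\la\mu_t^j,x-c_j\ra|\le D^{-1+o(1)},\\
|Q_j(t)|\le\la\mu_t^j,|x-c_j|^2\ra\le\la\mu_0^j,|x-c_j|^2\ra+D^{-1/3}\le27\rho^{(4-\beta)j}+D^{-1/3}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:pv}
Fix $j\le0$, and suppose that the cluster of level $j$ is $\Gamma_j[z^0]$. Let $x_0,x_1,x_2$ solve
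\[
\dot x_a=m^j\sum_{b\ne a}K(x_a-x_b)+f_j(t,x_a),\qquad x_a(0)=c_j+\rho^j\zeta_a(z^0).
\]
Write $x_a(t)=X(t)+\rho^j\zeta_a\big(e^{i\Lambda^jt}z(\Lambda^jt)\big)$. As long as $z$ stays in $\mathcal K$,
\[
\la\mu_t^j,(x-c_j)^n\ra=m^j\sum_a(x_a(t)-c_j)^n+O(D^{-\infty}),\qquad n=1,2 .
\]
\end{lemma}

\begin{proof}
Constants may depend on $j$, and we write the proof for $j=0$. Take $\delta>0$, depending only on $\mathcal K$, with $|x_a-x_b|\ge8\delta$. Define
\begin{gather*}
\phi_t=1+\sum_a\big(|\cdot-x_a|^2-1\big)\chi_\delta(\cdot-x_a),\\
e=\la\mu_t^0,\phi_t\ra,\qquad M_a=\la\mu_t^0,\chi_\delta(\cdot-x_a)\ra .
\end{gather*}
The mass of $\mu^0_t$ outside the three discs $B(x_a,\delta)$ is $O(e)$. So every term in \eqref{eq:local} that involves this mass is $O(e)$. In particular,
\[
|M_a(t)-1|\lesssim\int_0^te+O(D^{-\infty}).
\]
In the equation for $e$, pairs of points in the same disc contribute nothing. The remaining terms are
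\[
\sum_a\int_{B(x_a,\delta)}2(x-x_a)\cdot\Big[\sum_{b\ne a}\int_{B(x_b,\delta)}K(x-y)\mu_t^0(dy)+f_0(t,x)-\dot x_a\Big]\mu_t^0(dx).
\]
The bracket is $O(|x-x_a|+\sqrt e+\sum_b|M_b-1|)$, so this expression is $O(e+\sum_b|M_b-1|)$. Since $e(0)\lesssim\epsilon^2$ and $e^{CT}=D^{O(1)}$, Gr\"onwall's lemma gives $e+\sum_a|M_a-1|=O(D^{-\infty})$. The claim follows.
\end{proof}

We call $z$ the shape of cluster $j$. It solves \eqref{eq:F} up to a forcing term of size $D^{-2+o(1)}$.

\subsection{The exterior strain}

The signal will be of order $D^{-4}$, whereas the strain acting on a cluster is of order $D^{-2}$. We now show that, to the required precision, the strain is known in advance, except for the contribution of the quadrupoles.

\begin{lemma}\label{lem:slow}
Let $\varphi$ be a fixed smooth function with $|\nabla^n\varphi(x)|\lesssim\la x\ra^{-2-n}$ for $0\le n\le3$. There is a number $c_\varphi=O(1)$, determined by $\varphi,\beta,\rho,D$, such that
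\begin{multline*}
\la\mu_t,\varphi(\cdot/D)\ra=\sum_{j\in\mathbb Z}3m^j\varphi(\rho^j)\\
+D^{-2}\Big(c_\varphi t+\frac12\sum_{j\in\cJ}\int\nabla^2\varphi(\rho^j)[x-c_j,x-c_j]\,\mu_t^j(dx)+o(1)\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $\phi=\varphi(\cdot/D)$, and let $\phi_j$ be its affine Taylor polynomial at $c_j$. Put
\[
\tilde\phi=\phi-\sum_{j\in\cJ}\chi_{D^{1/2}}(\cdot-c_j)(\phi-\phi_j).
\]
By \eqref{eq:moments}, $\la\mu_t,\phi-\tilde\phi\ra$ equals the quadratic term of the statement up to $O(D^{-5/2+o(1)})$. A Taylor expansion on each cluster gives $\la\mu_0,\tilde\phi\ra=\sum_j3m^j\varphi(\rho^j)+o(D^{-2})$. It remains to compute $\cN(\mu_t,\tilde\phi)$.

We have $|\nabla^n\tilde\phi|\lesssim D^{-n}\la x/D\ra^{-2-n}$ for $n\le2$. We claim that
\begin{equation}\label{eq:weight}
|\widetilde H_{\tilde\phi}(x,y)|\lesssim D^{-2}\la x/D\ra^{-2}\la y/D\ra^{-2}.
\end{equation}
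By scaling, take $D=1$. If $|x-y|\le\frac14\max(\la x\ra,\la y\ra)$, use the bound on $\nabla^2\tilde\phi$. Otherwise, $\nabla\tilde\phi(x)\cdot[K(x-y)-K_1(-y)]$ is $O(\la x\ra^{-2}|y|^{-2})$ when $|y|\ge2\la x\ra$, and $O(\la x\ra^{-3}\la y\ra^{-1})$ when $|y|<2\la x\ra$. The other half of the kernel is symmetric. This proves \eqref{eq:weight}.

By Lemma \ref{lem:conf}, the measure $\la x/D\ra^{-2}\mu_t$ has bounded mass. So $\tilde\phi$ is a valid test function, by truncation. Outside $\bigcup_{j\in\cJ}B^j$, this measure has mass $O(\ell^{-\beta}+\ell^{\beta-2})$. Indeed, the region $|x|\ge D\ell/2$ contributes $O(\ell^{-\beta})$. The clusters with $\rho^j<1/\ell$ are surrounded by an annulus contained in $V$, so the mass inside it remains $O(\ell^{\beta-2})$. What is left lies in $V$.

Finally, $\tilde\phi$ is affine on each $B^j$. Therefore
\[
\widetilde H_{\tilde\phi}(x,y)=\widetilde H_\phi(c_j,c_l)+O(D^{-5/2+o(1)})\qquad\text{for }x\in B^j,\ y\in B^l,
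\]
including when $j=l$. Hence $\cN(\mu_t,\tilde\phi)=D^{-2}(c_\varphi+o(1/T))$, where
\[
c_\varphi=9D^2\sum_{j,l\in\cJ}m^{j+l}\widetilde H_\phi(c_j,c_l).\qedhere
\]
\end{proof}

Now apply Lemma \ref{lem:pv} with $j=0$. For bounded $\zeta$,
\begin{equation}\label{eq:taylor}
f_0(t,X+\zeta)-f_0(t,X)=i\,\overline{(-S_2\zeta+S_3\zeta^2-S_4\zeta^3)}+O(D^{-5+o(1)}),
\end{equation}
where $S_n(t)=\int_{|y-c_0|>D/3}(X(t)-y)^{-n}\mu_t(dy)$.

\begin{corollary}\label{cor:strain}
There are continuous functions $S_n^\circ(t)=O(D^{-2})$, determined by $\beta,\rho,D$, such that, as long as the shape of cluster $0$ stays in $\mathcal K$,
\[
S_2=S_2^\circ+3D^{-4}\sum_{j\in\cJ\setminus\{0\}}\frac{Q_j}{(1-\rho^j)^4}+o(D^{-4}),\qquad S_n=S_n^\circ+o(D^{-4})\quad(n=3,4).
\]
\end{corollary}

\begin{proof}
Lemma \ref{lem:slow} with $\varphi(y)=(y-1)\chi(8(y-1))$ gives $X(t)-c_0=D^{-1}(c_\varphi t/3+o(1))$. With $\varphi(y)=(1-y)^{-n}\big(1-\chi(8(y-1))\big)$, it gives the integrals $S_n$ with $c_0$ in place of $X$. For $n=2$ we have $\frac12\varphi''(\rho^j)=3(1-\rho^j)^{-4}$ if $j\neq0$. For $n=3,4$ the time-dependent part is $O(D^{-5}T)$.

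Replacing $c_0$ by $X$ changes $S_3$ and $S_4$ by $o(D^{-4})$. It changes $S_2$ by $-2(X-c_0)S_3+o(D^{-4})$, which is a known multiple of $D^{-4}t$ up to $o(D^{-4})$.
\end{proof}

\section{Transmission between scales}\label{sec:relay}

\subsection{The initial shape}

Let
\[
\fa=\coth\frac{\lambda\pi}4,\qquad\mathcal G(v)=\cos\Big(\frac2\lambda\log\frac{\fa+1}{\fa+v}\Big).
\]
Then $\mathcal G(\pm1)=\pm1$ and $\mathcal G'(\pm1)=0$. Fix $\eta>0$ such that $4\eta<\min(1,\fa-1)$ and
\begin{equation}\label{eq:eta}
|v\mp1|\le3\eta\quad\Longrightarrow\quad|\mathcal G(v)\mp1|\le\eta/4 .
\end{equation}
Put $c_*=\frac94|\dot q(0)J|>0$ and $\fs=3c_*\rho^4(1-\rho)^{-4}D^{-4}$. Define $t_0$, $t_1$, $T$ and an angle $\theta$ by
\begin{equation}\label{eq:times}
\begin{gathered}
t_1=\Lambda t_0,\qquad(\fa+1)\,\fs\,e^{\lambda(t_1-t_0)}=\kappa,\qquad T=t_1+\Lambda^2,\\
i\,q_\infty\,\dot q(0)\,J\,e^{i(4\theta+2t_0+2t_1)}>0 .
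\end{gathered}
\end{equation}
The two excursions of cluster $0$ will take place near the times $t_0$ and $t_1$. The second excursion of cluster $1$ then happens near time $t_1/\Lambda=t_0$. We write $L=e^{\lambda t_0}$, and note that
\[
L\asymp D^{4/(\Lambda-1)}\lesssim D^{1/25},\qquad e^{\lambda(t_1-t_0)}\asymp D^4,\qquad T\asymp\log D .
\]
Set
\[
z^\circ(t)=e^{i\theta}z^*(t-t_0),\qquad\psi=\nabla h(z^\circ),\qquad\gamma(s)=-\tfrac32e^{2i(\theta+t_0+s)}\dot q(s).
\]
From now on, $E_+$, $e_+$, $e_+^*$ and $z^{**}$ denote their rotations by $e^{i\theta}$. By \eqref{eq:sens},
\begin{equation}\label{eq:gamma}
\psi(t)\cdot\Sigma_{Se^{2it}}(z^\circ(t))=\re\big(S\gamma(t-t_0)\big).
\end{equation}
The function $\gamma$ and its derivatives are $O_*(e^{-2\lambda|s|})$.

Let $Q_j^\circ(t)=\rho^{(4-\beta)j}e^{2i\Lambda^jt}Q(z^\circ(\Lambda^jt))$. Consider the field \eqref{eq:taylor}, without its error term, and with the coefficients
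\[
S_2^\circ+3D^{-4}\sum_{j<0}(1-\rho^j)^{-4}Q_j^\circ,\qquad S_3^\circ,\qquad S_4^\circ .
\]
Let $f^\circ(t,z)$ be the term that this field adds to \eqref{eq:F}. It is determined by $\beta,\rho,D$, and $|f^\circ|+|\nabla_zf^\circ|\lesssim D^{-2}$ on $\mathcal K$.

\begin{lemma}
For large $D$ there is a solution $z^r$ of $\dot z^r=F(z^r)+f^\circ(t,z^r)$ on $[0,T]$ with $|z^r-z^\circ|\le D^{-1}$.
\end{lemma}

\begin{proof}
On $[2t_0,T]$, the equation for $\xi=z^r-z^\circ$ reads $\dot\xi=F'(E_+)\xi+r(t,\xi)$. Here $|r(t,0)|\lesssim D^{-2}$, and $r$ has Lipschitz constant $O(L^{-1}+|\xi|)$. Integrate the unstable component backward from $T$, and the other components forward from $2t_0$, with zero data. This solution operator has norm $O(T^2)$ on $L^\infty$. So a contraction argument gives a solution with $|\xi|\lesssim T^2D^{-2}$. We extend it backward to $[0,2t_0]$. By \eqref{eq:gron}, $|\xi|\lesssim L^2T^2D^{-2}$ there.
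\end{proof}

For $\varsigma\in\{0,1,-1\}$, define the shapes
\[
z^{(\varsigma)}=z^r(0)+\fs\,(\fa+\varsigma)\,\frac{\psi(0)}{|\psi(0)|^2}.
\]
By Lemma \ref{lem:three}(2), $|z^{(\varsigma)}-z^r(0)|\lesssim LD^{-4}$. An array is \emph{admissible with offset} $\varsigma$ if its clusters of level $j<0$ are $\Gamma_j[z^{(0)}]$ and its cluster of level $0$ is $\Gamma_0[z^{(\varsigma)}]$. Its clusters of positive level are arbitrary.

\subsection{The two states}

Let $\nu$ be a vaguely continuous path of nonnegative measures on $\C$, defined for $t\in[0,T]$. Let $R=D^{1/2}$. A \emph{$\delta$-track} of $\nu$ is a continuous path $y:[0,T]\to\C$ such that $y_0=D$ and, for all $t$,
\[
\la\nu_t,\chi_R(\cdot-y_t)\ra\ge3-\delta,\qquad\la\nu_t,\chi_{20R}(\cdot-y_t)\ra\le3+\delta .
\]
With $\nu_t^y=\chi_{6R}(\cdot-y_t)\nu_t$, we define
\[
Q^{\nu,y}(t)=\frac16\iint(x-x')^2\,\nu_t^y(dx)\,\nu_t^y(dx'),
\]
\[
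Y(\nu,y)=\frac1{c_*}\re\int_{-\Lambda^2}^{\Lambda^2}\gamma(s/\Lambda)\,Q^{\nu,y}(t_1+s)\,ds .
\]
For a measure of mass $3$, the double integral is the quadrupole moment about the barycenter.

\begin{definition}
The path $\nu$ is \emph{in state} $\pm$ if it has a $D^{-2}$-track $y$ with $|Y(\nu,y)\mp1|\le\eta$.
\end{definition}

This notion is invariant under continuous time-dependent translations that vanish at time $0$.

\begin{lemma}\label{lem:track}
For large $D$, any two $2D^{-2}$-tracks $y,y'$ of $\nu$ satisfy
\[
|Y(\nu,y)-Y(\nu,y')|\le\eta .
\]
\end{lemma}

\begin{proof}
If $4R<|y_t-y'_t|\le18R$, the ball $B(y_t,20R)$ would have mass at least $6-4D^{-2}$, which is impossible. By continuity, $|y_t-y_t'|\le4R$ for all $t$. Then
\[
|\chi_{6R}(\cdot-y_t)-\chi_{6R}(\cdot-y'_t)|\le\chi_{20R}(\cdot-y_t)-\chi_R(\cdot-y_t).
\]
So $\nu^y_t-\nu_t^{y'}$ has total variation at most $4D^{-2}$, and $|Q^{\nu,y}-Q^{\nu,y'}|\lesssim R^2D^{-2}=D^{-1}$.
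\end{proof}

For a path of measures $\mu$, let $\mu^{[k]}_t$ be $m^{-k}$ times the image of $\mu_{\Lambda^{-k}t}$ under $x\mapsto\rho^{-k}x$. This rescaling brings level $k$ to level $0$.

\subsection{Transmission result}

\begin{proposition}\label{prop:relay}
For every $\beta\in(0,2)$, one can choose $\rho$, and then $D$ arbitrarily large, so that the following hold for every frame solution $\mu$ whose datum is admissible with offset $\varsigma$.
\begin{enumerate}
\item The constant path $D$ is a $\frac12D^{-2}$-track of both $\mu$ and $\mu^{[1]}$.
\item Suppose that $\varsigma=0$ and $|Y(\mu^{[1]},D)\mp1|\le2\eta$, or that $\varsigma=\pm1$ and the cluster of level $1$ is $\Gamma_1[0]$. Then $|Y(\mu,D)\mp1|\le\eta/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemma \ref{lem:conf}. That lemma and \eqref{eq:moments} also give
\begin{equation}\label{eq:QQ}
Q^{\mu,D}(t)=Q_0(t)+o(1),\qquad Q^{\mu^{[1]},D}(s)=\rho^{\beta-4}Q_1(s/\Lambda)+o(1).
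\end{equation}
If the cluster of level $1$ is $\Gamma_1[0]$, then $Q_1=o(1)$ by \eqref{eq:moments}. So in both cases of (2),
\begin{equation}\label{eq:input}
|\varsigma+Y(\mu^{[1]},D)\mp1|\le2\eta .
\end{equation}

\emph{Step 1: the equation for the shape.} Fix $j<0$. The shape of cluster $j$ starts within $2D^{-1}$ of $z^\circ(0)$, and its own time runs up to $\Lambda^jT\le t_0+\Lambda$. By \eqref{eq:gron}, it stays within $O(LD^{-1})$ of $z^\circ$. Lemma \ref{lem:pv} then gives $Q_j=Q_j^\circ+o(1)$ on $[0,T]$. By \eqref{eq:moments}, the terms $(1-\rho^j)^{-4}Q_j$ with $j<0$ are $O(\Lambda^j+D^{-1/3})$, so this convergence can be summed over $j$.

Corollary \ref{cor:strain} now shows that the shape $z$ of cluster $0$ solves
\begin{equation}\label{eq:shape}
\dot z=F(z)+f^\circ(t,z)+g,\qquad g=\Sigma_{Se^{2it}}(z)+o(D^{-4}),
\end{equation}
where
\[
S(t)=3D^{-4}\sum_{j\in\cJ,\ j\ge1}(1-\rho^j)^{-4}Q_j(t)=O(D^{-4}).
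\]
This holds as long as $z\in\mathcal K$. The estimates below keep $z$ in the interior of $\mathcal K$, so it holds on all of $[0,T]$.

\emph{Step 2: the first excursion.} Let $\xi=z-z^r$ and $t_2=t_1-5t_0$. Then
\[
\dot\xi=F'(z^\circ)\xi+O\big((D^{-1}+|\xi|)|\xi|\big)+g,\qquad|\xi(0)|\lesssim LD^{-4}.
\]
By \eqref{eq:gron},
\begin{equation}\label{eq:xi}
|\xi(t)|\lesssim L^2D^{-4}e^{\lambda(t-t_0)}\asymp L^2e^{\lambda(t-t_1)}\le L^{-3}\qquad\text{on }[0,t_2].
\end{equation}
In particular, $|\psi||\xi|\lesssim L^2D^{-4}$ and $\int_0^{t_2}|\xi|\lesssim L^{-3}$. Since $\psi$ solves the adjoint equation, \eqref{eq:gamma} gives
\[
\psi(t_2)\cdot\xi(t_2)=\fs(\fa+\varsigma)+\re\int_0^{t_2}S(t)\gamma(t-t_0)\,dt+o(D^{-4}).
\]
We split the integral into three parts.
\begin{itemize}
\item The term $j=1$, on the window $|t-t_0|\le\Lambda$, equals $\fs\,(Y(\mu^{[1]},D)+o(1))$. This follows from \eqref{eq:QQ} and the substitution $\Lambda t=t_1+s$, because $\rho^{4-\beta}/\Lambda=\rho^4$.
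\item Outside the window, the term $j=1$ contributes $\fs\,(O_*(\Lambda e^{-\Lambda})+o(1))$, by \eqref{eq:moments}.
\item All the terms $j\ge2$ together contribute $D^{-4}(O_*(\rho^{8-2\beta})+o(1))$, again by \eqref{eq:moments}.
\end{itemize}
Therefore $\psi(t_2)\cdot\xi(t_2)=\fs(\fa+v)$, where
\begin{equation}\label{eq:v}
v=\varsigma+Y(\mu^{[1]},D)+O_*\big(\rho^{4-2\beta}+\Lambda e^{-\Lambda}\big)+o(1).
\end{equation}
Since $\beta<2$, we may take $\rho$ small and then $D$ large, so that \eqref{eq:input} implies $|v\mp1|\le3\eta$. Define
\[
\tau=\frac1\lambda\log\frac{\fa+1}{\fa+v}=O_*(1).
\]

\emph{Step 3: the second excursion.} Note that $e^{-\lambda(t_2-t_0)}\asymp L^5D^{-4}$. By Lemma \ref{lem:three}(2), \eqref{eq:times} and \eqref{eq:xi}, the unstable coordinate of $\xi(t_2)$ is
\[
\kappa^{-1}e_+^*\cdot\xi(t_2)=\kappa^{-1}e^{\lambda(t_2-t_0)}\fs(\fa+v)+O(L^2D^{-4})=e^{\lambda(t_2-t_1-\tau)}+o(L^{-5}).
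\]
On the other spectral subspaces, $e^{tF'(E_+)}$ grows at most linearly. By Duhamel's formula on $[t_0,t_2]$ and \eqref{eq:xi}, the corresponding components of $\xi(t_2)$ are bounded by a constant times
\begin{multline*}
T\Big(|\xi(t_0)|+\int_{t_0}^{t_2}\big[(e^{-\lambda(t-t_0)}+D^{-1}+|\xi|)|\xi|+D^{-4}\big]dt\Big)\\
\lesssim T\big(TL^2D^{-4}+D^{-1}+L^{-6}\big)=o(L^{-5}).
\end{multline*}
Also, $z^r(t_2)=E_++O(D^{-1})$. By Lemma \ref{lem:three}(3),
\[
z(t_2)=z^{**}(t_2-t_1-\tau)+o(L^{-5}).
\]
The forcing in \eqref{eq:shape} is $O(D^{-2})$, and $e^{\lambda(T-t_2)}\lesssim L^5$. So \eqref{eq:gron} gives
\[
z(t)=z^{**}(t-t_1-\tau)+o(1)\qquad\text{on }[t_2,T].
\]

\emph{Step 4: the emitted signal.} By Step 3 and Lemma \ref{lem:pv}, for $|s|\le\Lambda^2$,
\[
Q^{\mu,D}(t_1+s)=-3q_\infty e^{2i(\theta+t_1)}e^{2is}q(s-\tau)+o(1).
\]
An integration by parts gives
\begin{multline*}
\int_{-\Lambda^2}^{\Lambda^2}\gamma(s/\Lambda)q(s-\tau)e^{2is}ds\\
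=\frac i2\int_{-\Lambda^2}^{\Lambda^2}\Big[\gamma(s/\Lambda)\dot q(s-\tau)+\Lambda^{-1}\dot\gamma(s/\Lambda)q(s-\tau)\Big]e^{2is}ds+O_*(e^{-\Lambda}).
\end{multline*}
The first term on the right is $\frac i2\gamma(0)Je^{2i\tau}+O_*(\Lambda^{-1})$. A second integration by parts shows that the other term is $O_*(\Lambda^{-1})$. By the choice of $c_*$ and $\theta$,
\[
Y(\mu,D)=\cos2\tau+O_*(\Lambda^{-1})+o(1)=\mathcal G(v)+O_*(\Lambda^{-1})+o(1).
\]
For $\rho$ small and $D$ large, \eqref{eq:eta} concludes the proof.
\end{proof}

From now on $\rho$ and $D$ are fixed so that Lemma \ref{lem:track} and Proposition \ref{prop:relay} hold, and constants may depend on them.

Choose a sequence $\phi_1,\phi_2,\ldots\in C_c^\infty$ such that every $\phi\in C_c^2$ is a $C^2$ limit of members of the sequence supported in a common ball. The \emph{$n$-th defect} of a path $\mu$ is
\[
\mathcal E_n(\mu)=\max_{l\le n}\ \sup_{t\le T}\Big|\la\mu_t-\mu_0,\phi_l\ra-\int_0^t\cN(\mu_s,\phi_l)\,ds\Big| .
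\]

\begin{corollary}\label{cor:robust}
For every $M$ there is $n$ with the following property. Let $\mu$ be a vaguely continuous path of nonnegative measures satisfying \eqref{eq:morrey} and $\mathcal E_n(\mu)\le1/n$. Suppose that $\mu_0$ coincides with an admissible array on $\{1/n\le|x|\le n\}$. Then Proposition \ref{prop:relay} holds for $\mu$, with $D^{-2}$ in place of $\frac12D^{-2}$ and $\eta$ in place of $\eta/2$.
\end{corollary}

\begin{proof}
Otherwise there are counterexamples $\mu^n$ with $n\to\infty$. By \eqref{eq:morrey}, $\cN(\mu^n_t,\phi_l)$ is bounded for each $l$. So a subsequence converges vaguely, uniformly in time, to a continuous path $\mu$ that satisfies \eqref{eq:morrey}. Its datum is admissible.

The kernel $\widetilde H_\phi$ is continuous off the diagonal. By \eqref{eq:morrey}, the contributions to $\cN$ from near the diagonal and from near infinity are uniformly small. Hence $\cN$ passes to the limit, and $\mu$ is a frame solution. The hypotheses of Proposition \ref{prop:relay}(2) are closed, and all quantities in the conclusions are continuous under this convergence. This contradicts Proposition \ref{prop:relay}.
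\end{proof}

\section{Non-uniqueness of the solution}\label{sec:nonuniq}

\subsection{Approximating solutions}

Given $p$ and $\alpha$ as in Theorem \ref{thm:main}, choose $\beta\in(2-2\alpha,2/p)$. For a large $j_0$, set
\[
w_\star=\sum_{j\ge j_0}\Gamma_j[z^{(0)}].
\]
The $j$-th term is $O(\Lambda^j)$ and is supported on a set of area $O(\rho^{2j})$. Hence $w_\star\in L^{2/\beta,\infty}$, and $\|w_\star\|_{L^p}\to0$ as $j_0\to\infty$.

For $N>j_0$, we define $w_\star^{N,\pm}$ by modifying $w_\star$ as follows:
\begin{itemize}
\item level $N$ is replaced by $\Gamma_N[z^{(\pm1)}]$, and level $N+1$ by $\Gamma_{N+1}[0]$;
\item the levels $j>2N$ are removed, and level $2N$ is multiplied by $(1-m)^{-1}$.
\end{itemize}
These functions are smooth, have the same mass as $w_\star$, and are bounded in $L^{2/\beta,\infty}$ uniformly in $N$. They converge to $w_\star$ in $L^1\cap L^p$.

We also regularize the equation. Let $K^\delta=K_{BS}-\chi_\delta K$, which is smooth, odd and divergence-free, and take $\delta=\delta_N\le\rho^{2N}$. In the rough case, we replace $\mathbf Z$ by smooth paths $Z^N$ whose lifts converge to $\mathbf Z$. In the homogeneous Brownian case, we replace $\sigma_j$ by $\sigma_j*\bar\chi_{1/N}$.

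The regularized problem with datum $w_\star^{N,\pm}+\bar w_0$ is solved by Picard iteration for the particle flow, as in \cite{CF16}. This flow consists of measure-preserving diffeomorphisms \cite{Kun90}, and it is adapted in the Brownian case. We write the solution as $w^{N,\pm}=\mu+\bar w$, where $\mu$ and $\bar w$ are the images of $w_\star^{N,\pm}$ and $\bar w_0$ under the flow. Its velocity is $u=K^\delta*w^{N,\pm}$. The weak Lebesgue bound is preserved, so $\mu$ satisfies \eqref{eq:morrey} with a constant $M$ independent of $N$ and of the noise. Let $n$ be given by Corollary \ref{cor:robust}.

For large $k\le N$, we follow level $k$ with the point $b=b^k$ defined by $b_0=0$ and
\[
db=U\,dt+\sum_j\sigma_j(b)\circ dZ^j,\qquad U=(K^{D\rho^k}*\mu_t)(b)+(K^\delta*\bar w_t)(b).
\]
Here and below, $\sigma_j$ and $Z$ denote the regularized noise, with $Z=W$ in the Brownian case. Let $\mu'_t=\chi_{1/2}(\cdot-b_t)\mu_t$, regarded as a measure on the plane. For a test function $\phi$, write $\phi^k=\phi(\rho^{-k}(\cdot-b_t))$. Define $\nu^k$ by
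\[
\la\nu^k_{\Lambda^kt},\phi\ra=m^{-k}\la\mu'_t,\phi^k\ra,\qquad0\le t\le\Lambda^{-k}T .
\]
This path satisfies \eqref{eq:morrey} with the same $M$.

\begin{lemma}\label{lem:drift}
Let $\phi\in C^2$ be supported in a fixed ball. Uniformly in $N\ge k$ and in the noise, we have $|U|\lesssim\Lambda^{k/2}$ and
\[
(m\Lambda)^{-k}\la\mu_t,(u-U)\cdot\nabla\phi^k\ra=\cN(\nu^k_{\Lambda^kt},\phi)+O(k\Lambda^{-k}+m^k)\,\|\phi\|_{C^2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:morrey} and a dyadic decomposition, $|U|\lesssim k(1+\rho^{k(1-\beta)})$. This is $O(\Lambda^{k/2})$ because $\beta-1<\beta/2$. For $x$ near $b$,
\[
u(x)-U=(K_\delta*\mu')(x)-(K_{D\rho^k}*\mu')(b)+\tilde u(x)-\tilde u(b).
\]
Here $\tilde u$ collects the velocity of $\bar w$, the velocity of $\mu-\mu'$ and the smooth part of the periodic kernel. It is uniformly log-Lipschitz near $b$, so it contributes $O(k\Lambda^{-k})$. After symmetrization and rescaling, the first two terms give $\cN$, with $K_{\delta\rho^{-k}}$ in place of $K$ in $H_\phi$. By \eqref{eq:morrey}, this replacement costs $O((\delta\rho^{-k})^{2-\beta})=O(m^k)$.
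\end{proof}

Let $\cM$ be the closure of the finite signed measures in the dual of $W^{1,\infty}$, a separable Banach space. Consider the continuous paths $w=\mu+\bar w$ such that $\mu\ge0$, $\|\bar w_t\|_\infty\le\|\bar w_0\|_\infty$ and $\mu^{[k]}$ is in state $\pm$. On the torus, $\mu$ is first lifted periodically to the plane. Let $\cS_k^\pm$ be the closure of this set of paths in $C([0,\Lambda^{-k}T];\cM)$.

\begin{lemma}\label{lem:chain}
There is $k_0$, independent of $N$ and of the noise, such that the following hold for $k\ge k_0$.
\begin{enumerate}
\item $\cS_k^+\cap\cS_k^-=\emptyset$.
\item If $k\le N$ and $\mathcal E_n(\nu^l)\le1/n$ for all $l\in[k,N]$, then $w^{N,\pm}\in\cS_k^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\mu_++\bar w_+$ and $\mu_-+\bar w_-$ are paths as above, in opposite states and at distance at most $\varepsilon$. Test $\mu_+^{[k]}-\mu_-^{[k]}$ against any of the localized functions in the definitions of a track and of $Y$. The result is $O(C_k\varepsilon+\Lambda^{-k})$, uniformly in the position of the test function, because the rescaled backgrounds have density $O(\Lambda^{-k})$.

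So for $k$ large and $\varepsilon$ small, the track of $\mu_+^{[k]}$ is a $2D^{-2}$-track of $\mu_-^{[k]}$, and the two values of $Y$ along it differ by at most $\eta$. Lemma \ref{lem:track} then gives $2\le4\eta$, which is false.

(2) For $k_0$ large and $k_0\le l\le N$, the measure $\nu_0^l$ coincides with an admissible array on $\{1/n\le|x|\le n\}$. By Corollary \ref{cor:robust}, the constant path $D$ is a $D^{-2}$-track of $\nu^l$ and of $(\nu^l)^{[1]}$. On the relevant balls, these two paths are translates of $\mu^{[l]}$ and $\mu^{[l+1]}$.

For $l=N$, the offset is $\pm1$ and the cluster of level $1$ is $\Gamma_1[0]$. Hence $\mu^{[N]}$ is in state $\pm$. For $l<N$, the offset is $0$. If $\mu^{[l+1]}$ is in state $\pm$, then $|Y((\nu^l)^{[1]},D)\mp1|\le2\eta$ by Lemma \ref{lem:track}. By Corollary \ref{cor:robust}, $\mu^{[l]}$ is in state $\pm$. We conclude by downward induction.
\end{proof}

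It remains to show that the defects are small, and to let $N\to\infty$. For the limit we use the following fact. Let $\cB^\delta$ be defined as $\cB$, with the kernel $K^\delta$. If $w^N\to w$ in $\cM$ with a uniform bound in $L^1\cap L^p$, and $\varphi^N\to\varphi$ in $C^2$ with supports in a fixed compact set, then
\begin{equation}\label{eq:Bconv}
\cB^{\delta_N}(w^N,\varphi^N)\to\cB(w,\varphi).
\end{equation}
Indeed, the kernels are uniformly bounded, decay at infinity, and converge locally uniformly off the diagonal. The $L^p$ bound controls a neighbourhood of the diagonal.

\subsection{Rough noise}\label{sec:rough}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $\Phi^N$ be the flow of $\sum_j\sigma_j\dot Z^{N,j}$, and let $\Psi^N_t=(\Phi_t^N)^{-1}$. By the continuity theorem for rough flows \cite[Chapter 11]{FV10}, $\Phi^N\to\Phi$ and $\Psi^N\to\Phi^{-1}$ in $C([0,1];C^2)$. Therefore
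\[
\varepsilon_k:=\sup_N\sup_{t\le\Lambda^{-k}T}\|\Psi_t^N-\mathrm{id}\|_{C^2}\longrightarrow0\qquad\text{as }k\to\infty .
\]
For $\phi\in\{\phi_1,\dots,\phi_n\}$, consider the test function
\[
\Theta_t(x)=\phi\big(\rho^{-k}(\Psi_t^N(x)-\Psi_t^N(b_t))\big).
\]
The noise cancels exactly in the equation for $\la\mu_t,\Theta_t\ra$. What is left is
\[
\frac d{dt}\la\mu_t,\Theta_t\ra=\la\mu_t,(u-U)\cdot\nabla\Theta_t\ra+O(m^k|U|),
\]
where the error comes from $\nabla\Psi_t^N(x)-\nabla\Psi_t^N(b_t)=O(\rho^k)$. In the rescaled variables, $\Theta_t$ differs from $\phi$ by $O(\varepsilon_k)$ in $C^2$, and it is supported in a fixed ball. By Lemma \ref{lem:drift},
\[
\mathcal E_n(\nu^k)\lesssim\varepsilon_k+\Lambda^{-k/2}+m^k\qquad\text{uniformly in }N\ge k .
\]
By Lemma \ref{lem:chain}, there is $k_1$ such that $w^{N,\pm}\in\cS_k^\pm$ whenever $k_1\le k\le N$.

The functions $w^{N,\pm}$ satisfy \eqref{eq:mild} with $\Phi^N$ and $\cB^{\delta_N}$, and they are bounded in $L^p$. By the Arzel\`a--Ascoli theorem, subsequences converge in $C([0,1];\cM)$ to limits $w^\pm$. These satisfy \eqref{eq:mild} with datum $w_0$, by \eqref{eq:Bconv}. They belong to $\cS_k^\pm$ for all $k\ge k_1$, so they differ on every initial interval.

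Finally, the smooth divergence-free fields $(\nabla\Phi^N)^{-1}u^N\circ\Phi^N$ converge in $L^1_{t,x}$ to $(\nabla\Phi)^{-1}u\circ\Phi$, which belongs to $L^\infty_tW^{1,p}$. By the stability theorem for regular Lagrangian flows \cite{DL89,Amb04}, their flows converge in measure, uniformly in time. Since the data converge in $L^p$, we obtain $w^\pm_t=(\Phi_t\circ X^\pm_t)_\#w_0$. The $L^p$ norm is thus conserved, and weak continuity implies $w^\pm\in C_tL^p$.
\end{proof}

\subsection{Brownian noise}\label{sec:brown}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Uniformly in $N$, the regularized noise satisfies
\[
\sum_j|\sigma_j(x)-\sigma_j(y)|^2\lesssim|x-y|^{2\alpha}.
\]
Its It\^o correction $\frac12\operatorname{div}\mathsf A$ is Lipschitz, and it vanishes in the homogeneous case.

Let $x_t$ be a particle trajectory. We apply It\^o's formula to $\phi(\rho^{-k}(x_t-b_t))$, and integrate over the initial position against $m^{-k}w_\star^{N,\pm}$. The noise enters only through the differences $\sigma_j(x_t)-\sigma_j(b_t)$, with $|x_t-b_t|\lesssim\rho^k$. On the interval $[0,\Lambda^{-k}T]$, both the quadratic variation of the martingale and the second order term are therefore bounded by a constant times
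\[
\Lambda^{-k}\rho^{-2k}\rho^{2\alpha k}=\rho^{k(\beta+2\alpha-2)}.
\]
The exponent is positive by the choice of $\beta$. The correction $\frac12\operatorname{div}\mathsf A$ contributes $O(\Lambda^{-k})$. By Lemma \ref{lem:drift} and Doob's inequality, there is $c>0$ such that
\[
\E\,\mathcal E_n(\nu^k)^2\lesssim\rho^{ck}\qquad\text{uniformly in }N\ge k .
\]
Chebyshev's inequality, a union bound and Lemma \ref{lem:chain} give
\[
\mathbb P(w^{N,\pm}\notin\cS_k^\pm)\lesssim\rho^{ck},\qquad k_0\le k\le N .
\]
By Lemma \ref{lem:tight}, a subsequence of $(w^{N,+},w^{N,-},W)$ converges in law to a pair of weak solutions $w^\pm$ with datum $w_0$, driven by the same Brownian motions. The sets $\cS_k^\pm$ are closed, so $\mathbb P(w^\pm\notin\cS_k^\pm)\lesssim\rho^{ck}$.

By the Borel--Cantelli lemma, the law of $w^\pm$ is concentrated on the paths that belong to $\cS_k^\pm$ for all large $k$. These two sets of paths are disjoint. They depend only on the restriction to $[0,\tau]$, for any $\tau>0$.
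\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
Let $p<1/(1-\alpha)$. Our solutions are bounded in $L^1$, so we may increase $p$ and assume $2/(2-\alpha)\le p<1/(1-\alpha)$. Choose $\bar w_0\in C_c^\infty$ so that $w_0$ has zero integral. Then $w_0\in L^p\cap\dot H^{-1}$. By Lemma \ref{lem:energy}, the two solutions belong to the class \eqref{eq:class}.

In this class $u\in L^2_tH^{1-\alpha}\subset L^2_tL^{2/\alpha}$. Since $1/p+\alpha/2\le1$, the product $uw$ is locally integrable, and $\cB(w,\varphi)=\la uw,\nabla\varphi\ra$ by mollification. Thus $w^\pm$ are solutions in the sense of \cite{BG26}, and their laws are different.
\end{proof}

\appendix

\section{A compactness argument}

\begin{lemma}\label{lem:tight}
In the Brownian case, the laws of $(w^{N,+},w^{N,-},W)$ are tight in $C([0,1];\cM)^2\times C([0,1];\R^{\mathbb N})$. Every limit consists of two weak solutions with datum $w_0$, defined on the same stochastic basis and driven by the same Brownian motions.
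\end{lemma}

\begin{proof}
The norms in $L^1\cap L^p$ are conserved, and $|\cB^\delta(w,\varphi)|\lesssim\|w\|_{L^1}^2\|\varphi\|_{C^2}$. Hence
\[
\E|\la w_t^{N,\pm}-w_s^{N,\pm},\varphi\ra|^4\lesssim_\varphi|t-s|^2 .
\]
On the plane, we also test the equations for $\mu$ and $|\bar w|$ with $1-\chi_R$. The self-interaction of $\mu$ is $O(R^{-2})$ after symmetrization. The other drift terms are $O(R^{-1})$, because $|K|*|\bar w|$ is bounded, and the martingales are $O(R^{-1})$ in $L^2$. So $\E\sup_t\int_{|x|>2R}|w^{N,\pm}_t|\to0$ as $R\to\infty$, uniformly in $N$. Tightness follows.

We pass to almost sure convergence by Skorokhod's theorem. The increments of $W$ are independent of the past of the triple, and this persists in the limit. The nonlinear term converges by \eqref{eq:Bconv}. The regularized fields $x\mapsto(\sigma_j(x))_j$ converge locally uniformly in $\ell^2$, to a continuous $\ell^2$-valued map. So the stochastic integrands converge boundedly in $\ell^2$, and the stochastic integrals converge in probability. The bounds in $L^1\cap L^p$ pass to the limit by lower semicontinuity.
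\end{proof}

\section{An energy estimate for Kraichnan noise}

The following is a version, for our approximations, of the estimate of Coghi and Maurelli \cite{CM23}.

\begin{lemma}\label{lem:energy}
For Kraichnan noise, let $\bar w_0\in C_c^\infty$ and $\int w_0=0$. If $\delta_N\to0$ fast enough, then $w^\pm\in L^2_{\omega,t}(\dot H^{-1}\cap\dot H^{-\alpha})$.
\end{lemma}

\begin{proof}
The approximating data have zero integral and a common compact support, and they are bounded in $L^p$. So they are bounded in $\dot H^{-1}$.

Let $s_N(l)P_l^\perp$ be the spectral density of the regularized noise. The function $s_N$ is radial and nonnegative, and $s_N(l)\gtrsim\la l\ra^{-2-2\alpha}$ for $|l|\le cN$. Put $e_t(\xi)=\E|\hat w^{N,\pm}_t(\xi)|^2$. By It\^o's formula, the noise contributes to $\partial_te_t(\xi)$ the term
\[
\int s_N(l)\,|P_l^\perp\xi|^2\big(e_t(\xi-l)-e_t(\xi)\big)\,dl .
\]
We integrate the equation for $e_t$ against $|\xi|^{-2}$. All terms converge absolutely, since $w^{N,\pm}$ is bounded in $L^1\cap L^\infty$ for fixed $N$. The mean of $|P_l^\perp\xi|^2/|\xi+l|^2$ over the circle $|l|=r$ is $\frac12\min(1,|\xi|^2/r^2)$. So the noise contributes
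\[
-\frac12\int e_t(\xi)\int_{|l|>|\xi|}s_N(l)\Big(1-\frac{|\xi|^2}{|l|^2}\Big)dl\,d\xi\le-c'\int_{|\xi|\le cN/4}\la\xi\ra^{-2\alpha}e_t(\xi)\,d\xi .
\]
The nonlinear term would vanish for the exact kernel. Since $\|K-K^{\delta}\|_{L^1}\lesssim\delta$, it is bounded by $C_N\delta_N$, and we choose $\delta_N\le1/C_N$. Thus
\[
\sup_t\E\|w_t^{N,\pm}\|_{\dot H^{-1}}^2+\int_0^1\int_{|\xi|\le cN/4}\la\xi\ra^{-2\alpha}e_t(\xi)\,d\xi\,dt\lesssim1 .
\]
The claim follows by lower semicontinuity.
\end{proof}

\end{document}
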